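\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\numberwithin{equation}{section}
\title{\bf P\'olya's inequality for the first $d$ positive\\ Neumann eigenvalues in dimension $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove P\'olya's conjecture for the first $d$ positive Neumann eigenvalues of every open set of finite volume in $\R^d$. In particular, in every dimension $d\ge3$ we settle the conjecture for the third positive eigenvalue, the first case not covered by the theorems of Szeg\H{o}--Weinberger and Bucur--Henrot. Write $0=\mu_0\le\mu_1\le\cdots$ for the Neumann spectrum. The underlying estimate, valid for all $k\ge1$, is
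\[
 \mu_k(\Omega)\le\mu_1(B),\qquad |B|=2^{1-k}|\Omega|,
\]
where $B$ is a ball. It also shows that $\mu_d$ lies below the first Dirichlet eigenvalue when $d\ge5$. In the plane, a Green function with three poles gives $\mu_3|\Omega|\le12.88\,\pi$ for Lipschitz domains of any connectivity; we do not reach the conjectured constant $12\pi$ there. The proofs use trial fields with several branches, a comparison of each branch with a model ball, and simultaneous centering against $k$ weights.

\vskip0.1in
\noindent\textbf{Mathematics Subject Classification:} 35P15; 55R40
\end{abstract}

\section{Introduction and main results}\label{sec:intro}
P\'olya~\cite{Polya54} conjectured that the leading term of Weyl's law bounds every Neumann eigenvalue of a Euclidean domain from above. With $\omega_d$ the volume of the unit ball and $\mu_0=0$, the conjecture reads
\begin{equation}
 \mu_k(\Omega)\le4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d},
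 \qquad \Omega\subset\R^d,\quad k\ge1.
 \label{eq:polya}
\end{equation}
P\'olya~\cite{Polya61} and Kellner~\cite{Kellner} proved it for tiling domains. It has since been verified for disks and balls~\cite{FLPS23,FLPS26,LiBall}, and for annuli and spherical shells~\cite{DaiSun,LiShell}. Tang--Wang~\cite{TW} proved the Dirichlet conjecture for simply connected planar domains, and a Neumann counterpart is announced there. For arbitrary domains, Kr\"oger~\cite{Kroger} obtained \eqref{eq:polya} with the additional factor $((d+2)/2)^{2/d}$. Further estimates toward the conjecture appear in~\cite{Filonov,HJLW}.

Without assumptions on the domain, \eqref{eq:polya} has been established, to our knowledge, only for two indices; see the recent account in~\cite{DaiSun}. The case $k=1$ follows from the ball comparison of Szeg\H{o}~\cite{Szego} and Weinberger~\cite{Weinberger}. The case $k=2$ follows from the two-ball comparison of Bucur--Henrot~\cite{BH}, obtained earlier for simply connected planar domains by Girouard--Nadirashvili--Polterovich~\cite{GNP}.

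We prove \eqref{eq:polya} for all $k\le d$ and all domains. The new cases are $3\le k\le d$, beginning with the third eigenvalue in $\R^3$.

\paragraph{Setting.}
Let $d\ge2$ and let $\Omega\subset\R^d$ be a nonempty open set of finite volume. It need not be bounded or connected. For $u\in H^1(\Omega)$ put
\[
 E(u)=\int_\Omega|\nabla u|^2\,dx,\qquad M(u)=\int_\Omega|u|^2\,dx.
\]
For a field with values in a Euclidean space or in $\C$, these quantities are summed over orthonormal real components. Define
\[
 \mu_k(\Omega)=\inf_{\substack{S\subset H^1(\Omega)\\ \dim S=k+1}}\ \max_{0\ne u\in S}\frac{E(u)}{M(u)},\qquad k\ge0.
\]
On a bounded Lipschitz domain these are the Neumann eigenvalues, repeated according to multiplicity. We write $p_d^2$ for the value of $\mu_1$ on the unit ball, and $\lambda_1(\Omega)$ for the first Dirichlet eigenvalue.

\begin{theorem}\label{thm:polya}
Let $d\ge2$ and let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$. Then
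\[
 \mu_k(\Omega)<4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d}
 \qquad\text{for }1\le k\le d.
\]
\end{theorem}

This is a consequence of a comparison that holds at every index.

\begin{theorem}\label{thm:ball}
Under the same assumptions, for every $k\ge1$,
\begin{equation}
 \mu_k(\Omega)\le p_d^2\Bigl(\frac{2^{k-1}\omega_d}{|\Omega|}\Bigr)^{2/d}.
 \label{eq:ball}
\end{equation}
The right-hand side is the first positive Neumann eigenvalue of a ball of volume $2^{1-k}|\Omega|$.
\end{theorem}

Levine--Weinberger~\cite{LW} showed that on a convex domain the $(j+d)$-th Neumann eigenvalue, counting the zero eigenvalue as the first, does not exceed the $j$-th Dirichlet eigenvalue. They asked whether convexity can be dropped. Theorem~\ref{thm:ball} answers the case $j=1$ in dimensions five and higher.

\begin{corollary}\label{cor:LW}
If $d\ge5$, then $\mu_d(\Omega)<\lambda_1(\Omega)$ for every open $\Omega\subset\R^d$ with $0<|\Omega|<\infty$.
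\end{corollary}

In the plane, Green functions with several poles improve on \eqref{eq:ball}.

\begin{theorem}\label{thm:plane}
Every bounded Lipschitz domain $\Omega\subset\R^2$, of any connectivity, satisfies
\[
 \mu_3(\Omega)\,|\Omega|\le\frac{322}{25}\,\pi=12.88\,\pi,
 \qquad
 \mu_4(\Omega)\,|\Omega|\le\frac{75}{4}\,\pi=18.75\,\pi.
\]
\end{theorem}

\begin{remark}
In $\R^3$, \eqref{eq:ball} gives $\mu_3|\Omega|^{2/3}<28.5$. P\'olya's constant is about $31.6$, and Kr\"oger's is about $58.2$. In Theorem~\ref{thm:plane}, the conjectured constants are $12\pi$ and $16\pi$, and Kr\"oger's are $24\pi$ and $32\pi$.
\end{remark}

\paragraph{Method and related results.}
For Theorem~\ref{thm:plane} we follow the scheme that Liu--Long--Zou~\cite{LLZ} used for the second positive eigenvalue of curved membranes, which builds on the one-pole method of Provenzano--Savo~\cite{PS}. They form a trial field from the difference of two Green functions and compare each of its two sign branches with a model disk. The comparison holds for every position of the poles. They then extend the field to degenerate positions and use its identities on the boundary of the parameter space to compute a nonzero degree. This selects a field orthogonal to two prescribed weights at once.

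We work with $k$ weights. In $\R^d$ we use the folded field of Bucur--Henrot~\cite{BH}, which also has two branches. We fold $k-1$ times, which produces at most $2^{k-1}$ branches. The new point is the centering. We let the target space turn with the fold, so that the boundary identities disappear and the parameters form a closed manifold, a tower of projective bundles. The moments become a section of a vector bundle whose top Stiefel--Whitney class is nonzero.

In the plane we use $k$ signed poles directly. The degree $-2$ of~\cite{LLZ} becomes $\pm k!$. A small conductivity outside $\Omega$ removes the need for simple connectivity. Fixed monotone profiles suffice for our constants, so we do not need the positive-kernel optimization of~\cite{LLZ}.

Folding goes back to Nadirashvili~\cite{Nadirashvili} and to~\cite{GNP}. Degree arguments for a single fold in higher dimensions are due to Petrides~\cite{Petrides}, Karpukhin--Stern~\cite{KS}, and Freitas--Laugesen~\cite{FL}. The radial profile and the mass transplantation in Proposition~\ref{prop:fold} are Weinberger's. The uniqueness of the center of mass by convexity is taken from Laugesen~\cite{Laugesen}, and the area comparison in Proposition~\ref{prop:green} is of Szeg\H{o}'s type.

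\paragraph{Scope of the main results.}
For $k=1,2$, inequality \eqref{eq:ball} is the sharp result of~\cite{Weinberger,BH}. We make no claim of sharpness for $k\ge3$. Since the factor $2^{k-1}$ grows faster than $k$, the method reaches only finitely many indices in each dimension. In particular, we do not prove \eqref{eq:polya} for $d=2$, $k=3$: Theorem~\ref{thm:plane} exceeds the conjectured value by a little over seven percent.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the variational principle and the facts needed about the ball. Section~\ref{sec:fields} constructs the two families of trial fields and bounds their Rayleigh quotients for all parameters. Section~\ref{sec:center} selects the parameters, and Section~\ref{sec:conclusion} proves the stated results.

\section{Analytic preliminaries and the model ball}\label{sec:prelim}
We first reduce each upper bound to the construction of one field with $k$ vanishing moments.

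\subsection{The variational principle}
\begin{lemma}\label{lem:maxmin}
Let $k\ge1$ and $\mu>0$. Suppose that for every choice of real $\phi_1,\dots,\phi_{k-1}\in L^2(\Omega)$ there is a nonzero $H^1$ field $F$ on $\Omega$, with values in a finite-dimensional Euclidean space, such that $E(F)\le\mu M(F)$ and
\begin{equation}
 \int_\Omega F\,dx=\int_\Omega\phi_1F\,dx=\dots=\int_\Omega\phi_{k-1}F\,dx=0.
 \label{eq:moments}
\end{equation}
Then $\mu_k(\Omega)\le\mu$.
\end{lemma}
\begin{proof}
The constant function is in the kernel of the Neumann Laplacian. Apply the max--min principle~\cite[Section~XIII.1]{RS} on its orthogonal complement. It expresses $\mu_k$ as the supremum, over $\phi_1,\dots,\phi_{k-1}$, of the infimum of $E/M$ among functions orthogonal to $1,\phi_1,\dots,\phi_{k-1}$. Every component of $F$ is such a function, and some nonzero component has quotient at most $\mu$.
\end{proof}

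\subsection{The radial profile}
Fix $R>0$ and put $\mu=p_d^2/R^2$. The first positive Neumann eigenspace of the ball $B_R$ is spanned by the functions $f(|y|)y_i/|y|$, where
\begin{equation}
 f''+\frac{d-1}{r}f'+\Bigl(\mu-\frac{d-1}{r^2}\Bigr)f=0,
 \qquad f(0)=0,\quad f'(R)=0,\quad f(R)=1.
 \label{eq:ode}
\end{equation}
The function $f$ is a multiple of $r^{1-d/2}J_{d/2}(p_dr/R)$, and $f'>0$ on $[0,R)$; see~\cite{Weinberger}. Extend $f$ by $1$ for $r>R$. On any $d$-dimensional Euclidean space define
\[
 W(y)=f(|y|)\frac{y}{|y|},\qquad W(0)=0.
\]
This field is Lipschitz, and $|W|\le1$.

\begin{lemma}\label{lem:profile}
One has $|\nabla W(y)|^2-\mu|W(y)|^2=h(|y|)$, where $h$ is bounded and nonincreasing and $\int_{B_R}h(|y|)\,dy=0$.
\end{lemma}
\begin{proof}
Here $h=b-\mu f^2$ with $b=f'^2+(d-1)f^2/r^2$. On $(0,R)$, equation \eqref{eq:ode} gives
\[
 b'=-2\mu ff'-2(d-1)\frac{(rf'-f)^2}{r^3}\le0.
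\]
For $r\ge R$ one has $b=(d-1)/r^2$. Thus $b$ is continuous and nonincreasing, while $f^2$ is nondecreasing. The integral vanishes because each component of $W$ is a Neumann eigenfunction on $B_R$ with eigenvalue $\mu$.
\end{proof}

\begin{lemma}\label{lem:pd}
For every $d\ge2$,
\[
 p_d^2\le\frac{(d+2)(d+5)(d+6)}{d^2+12d+38}<d+\frac32.
\]
\end{lemma}
\begin{proof}
Test the unit ball with the mean-zero function $y_1(3-|y|^2)$. For its radial factor $\varphi=3r-r^3$,
\begin{align*}
 \int_0^1\Bigl(\varphi'^2+\frac{d-1}{r^2}\varphi^2\Bigr)r^{d-1}\,dr&=\frac{4(d+5)}{d+4},\\
 \int_0^1\varphi^2r^{d-1}\,dr&=\frac{4(d^2+12d+38)}{(d+2)(d+4)(d+6)}.
\end{align*}
This gives the first inequality. After clearing the denominator, the second becomes $d^2/2+4d-3>0$.
\end{proof}

\section{Trial fields with several branches}\label{sec:fields}
The estimates in this section hold for every value of the parameters, including degenerate ones. No moment condition is used yet.

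\subsection{Iterated folds}
Let $V$ be a Euclidean space of dimension $d$, and let $e=(0,1)\in V\oplus\R$. Every line $\ell\subset V\oplus\R$ through the origin is spanned by a vector
\[
 \sin\alpha\;n+\cos\alpha\;e,\qquad n\in V,\quad|n|=1,\quad 0\le\alpha\le\pi/2.
\]
Write $x\in V$ as $x=x^\perp+sn$ with $x^\perp\perp n$. For $\alpha>0$ define
\begin{equation}
 P_\ell x=x^\perp+\bigl(t-|s-t|\bigr)(\cos\alpha\;n-\sin\alpha\;e),\qquad t=\cot\alpha,
 \label{eq:fold}
\end{equation}
and for $\alpha=0$ put $P_\ell x=x$. In words, $P_\ell$ folds $V$ along the hyperplane $\{s=t\}$ and then rotates the result into $\ell^\perp$.

\begin{lemma}\label{lem:fold}
The map $P_\ell:V\to\ell^\perp$ depends only on $\ell$, and $(\ell,x)\mapsto P_\ell x$ is continuous on $\PP(V\oplus\R)\times V$. Moreover $|P_\ell x|\le|x|$, and $V$ is the union of two closed half-spaces on each of which $P_\ell$ agrees with an affine isometry $V\to\ell^\perp$.
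\end{lemma}
\begin{proof}
The unit vector $\cos\alpha\;n-\sin\alpha\;e$ is orthogonal to $\ell$ and to $x^\perp$. The coefficient $t-|s-t|$ equals $s$ for $s\le t$ and $2t-s$ for $s\ge t$. Since $t\ge0$, its absolute value is at most $|s|$. This proves the last sentence of the lemma.

For $0<\alpha<\pi/2$, the line determines $(\alpha,n)$. For $\alpha=\pi/2$ it determines $n$ only up to sign, but then
\begin{equation}
 P_\ell x=x^\perp+|s|\,e,
 \label{eq:foldface}
\end{equation}
which is unchanged when $n$ is replaced by $-n$. If $|x|\le\cot\alpha$, then $|P_\ell x-x|\le\alpha|x|$. Hence the formula is continuous in $(\alpha,n,x)$ up to $\alpha=0$, and it descends continuously to the projective space.
\end{proof}

The definition uses only the inner product of $V$, so it can be applied in each fiber of a Euclidean vector bundle. Let $X_0$ be a point and $V_0=\R^d$. Define inductively
\[
 X_j=\PP(V_{j-1}\oplus\R).
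\]
This is a bundle over $X_{j-1}$ with fiber $\R\PP^d$, so $X_j$ is a closed manifold of dimension $jd$. Let $L_j$ be its tautological line bundle and $V_j=L_j^\perp$. Then $V_j$ has rank $d$ and, with pullbacks understood,
\begin{equation}
 L_j\oplus V_j=V_{j-1}\oplus\R\qquad\text{over }X_j.
 \label{eq:splitting}
\end{equation}
A point $\xi\in X_m$ is a sequence of lines $(\ell_1,\dots,\ell_m)$. Let $V_\xi$ be the fiber of $V_m$ over $\xi$, and set
\[
 \Phi_\xi=P_{\ell_m}\circ\dots\circ P_{\ell_1}:\R^d\longrightarrow V_\xi.
\]
For $m=0$ this is the identity. By Lemma~\ref{lem:fold}, $\Phi_\xi(x)$ is continuous in $(\xi,x)$ and $|\Phi_\xi(x)|\le|x|$.

\begin{proposition}\label{prop:fold}
The image under $\Phi_\xi$ of Lebesgue measure on $\Omega$ has a density $\rho$ with $0\le\rho\le2^m$. If $R$ is chosen so that $2^m|B_R|=|\Omega|$, then for every $\xi\in X_m$ and $v\in V_\xi$ the field
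\[
 F=W(\Phi_\xi-v)
\]
is a nonzero element of $H^1(\Omega;V_\xi)$ and satisfies $E(F)\le p_d^2R^{-2}M(F)$.
\end{proposition}
\begin{proof}
\emph{The branches.} By induction on $m$, the space $\R^d$ is a union of at most $2^m$ convex polyhedra with disjoint interiors, on each of which $\Phi_\xi$ agrees with an affine isometry. Indeed, the next fold cuts each polyhedron into at most two. Each polyhedron contributes at most $1$ to the density, so $\rho\le2^m$.

\emph{The comparison.} The field $F$ is bounded and Lipschitz, and it is nonzero almost everywhere. Since $|\Omega|<\infty$, it lies in $H^1$. The chain rule on each polyhedron gives, with $\mu=p_d^2/R^2$,
\[
 E(F)-\mu M(F)=\int_{V_\xi}h(|y-v|)\,\rho(y)\,dy.
\]
Let $\rho_*$ equal $2^m$ on the ball of radius $R$ about $v$ and $0$ elsewhere. Then $\int\rho_*=\int\rho$, and $\int h(|y-v|)\rho_*\,dy=0$ by Lemma~\ref{lem:profile}. Therefore
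\[
 E(F)-\mu M(F)=\int_{V_\xi}\bigl(h(|y-v|)-h(R)\bigr)(\rho-\rho_*)\,dy.
\]
Inside the ball the first factor is nonnegative and the second is nonpositive. Outside it the signs are reversed. The integral is thus at most zero.
\end{proof}

\subsection{Green functions with several poles}\label{sec:green}
In this subsection $\Omega\subset\C$ is bounded and Lipschitz. After scaling, assume $\overline\Omega\subset\D$. Given $\delta>0$, choose $\sigma\in C^\infty(\overline\D)$ with
\begin{equation}
 0<\sigma\le1,\qquad \sigma=1\ \text{on }\Omega,\qquad \int_{\D\setminus\Omega}\sigma\,dx\le\delta.
 \label{eq:sigma}
\end{equation}
This is possible because $\partial\Omega$ has zero area. For $a\in\D$ let $\psi_a$ be the Green function defined by
\[
 -\operatorname{div}(\sigma^{-1}\nabla\psi_a)=2\pi\delta_a\ \text{ in }\D,\qquad \psi_a=0\ \text{ on }\partial\D.
\]
It is smooth on $\overline\D\setminus\{a\}$ and tends to $+\infty$ at $a$. Put $\psi_a=0$ when $|a|=1$. The one-form $\theta_a=-\sigma^{-1}{*}d\psi_a$ will be the differential of the phase.

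\begin{lemma}\label{lem:phase}
There are unimodular functions $\chi_a$, $a\in\overline\D$, with the following properties. Each $\chi_a$ is smooth on $\D\setminus\{a\}$, where $d\chi_a=i\chi_a\theta_a$. For $|a|=1$ one has $\chi_a\equiv-a$. The maps $a\mapsto\psi_a$ and $a\mapsto\chi_a$ are continuous from $\overline\D$ to $L^1(\D)$.
\end{lemma}
\begin{proof}
Fix $1<p<2$. By Morrey's inequality, evaluation at $a$ is an element of $W^{-1,p}(\D)$ that depends continuously on $a\in\overline\D$ and vanishes for $|a|=1$. The operator $\operatorname{div}(\sigma^{-1}\nabla\,\cdot\,)$ has smooth coefficients, so it is an isomorphism from $W^{1,p}_0(\D)$ onto $W^{-1,p}(\D)$; see~\cite{Simader}. Hence $\psi_a\in W^{1,p}_0$ and $\theta_a\in L^p$ depend continuously on $a\in\overline\D$.

Let $\theta_a^0$ be the form obtained in the same way for $\sigma\equiv1$. It is the differential of the argument of
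\[
 \chi_a^0(z)=\frac{z-a}{1-\bar az}\Big/\Bigl|\frac{z-a}{1-\bar az}\Bigr|,
\]
and $\chi_a^0\equiv-a$ when $|a|=1$. The forms $\theta_a$ and $\theta_a^0$ have the same distributional exterior derivative in $\D$. Thus $\theta_a-\theta_a^0=d\eta_a$ for a unique real $\eta_a\in W^{1,p}(\D)$ of mean zero. By the Poincar\'e inequality, $\eta_a$ depends continuously on $a$. It is smooth away from $a$, and it vanishes identically when $|a|=1$. Take $\chi_a=\chi_a^0e^{i\eta_a}$.
\end{proof}

Fix signs $\varepsilon_1,\dots,\varepsilon_k\in\{\pm1\}$, of which $n_+\ge1$ are positive and $n_-\ge1$ are negative. Let $g_\pm\in C^1[0,1]$ be nondecreasing, with $g_\pm(0)=0$ and $g_\pm(1)=1$. Join them into one Lipschitz profile by setting
\[
 u(t)=g_\pm\bigl(e^{-|t|/n_\pm}\bigr)\qquad\text{for }\pm t\ge0.
\]
For $\mathbf a=(a_1,\dots,a_k)\in\overline\D^{\,k}$ define
\begin{equation}
 H=\sum_{j=1}^k\varepsilon_j\psi_{a_j},\qquad
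 \chi=\prod_{j=1}^k\chi_{a_j}^{\varepsilon_j},\qquad
 F_{\mathbf a}=u(H)\,\chi.
 \label{eq:greenfield}
\end{equation}
The model energy and mean mass of a profile $g$ are
\[
 \mathcal E_n(g)=2\pi\int_0^1\Bigl(rg'^2+\frac{n^2g^2}{r}\Bigr)dr,
 \qquad \mathcal M(g)=2\int_0^1g^2r\,dr.
\]

\begin{proposition}\label{prop:green}
For every $\mathbf a\in\overline\D^{\,k}$, the field $F_{\mathbf a}$ belongs to $H^1(\Omega;\C)$, and
\[
 E(F_{\mathbf a})\le\mathcal E_{n_+}(g_+)+\mathcal E_{n_-}(g_-),\qquad
 M(F_{\mathbf a})\ge|\Omega|\min\{\mathcal M(g_+),\mathcal M(g_-)\}-\delta.
\]
\end{proposition}
\begin{proof}
\emph{Flux.} Discard the poles on $\partial\D$, and cancel coinciding poles of opposite signs. This leaves $H$ unchanged and alters $\chi$ only by a constant unimodular factor. At most $n_\pm$ poles of sign $\pm$ remain, counted with multiplicity. If $t>0$ is a regular value of $\pm H$, then $\{\pm H>t\}$ is smoothly bounded and relatively compact in $\D$. It contains the poles of sign $\pm$ and no others. The divergence theorem gives
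\begin{equation}
 \int_{\{\pm H=t\}}\sigma^{-1}|\nabla H|\,ds\le2\pi n_\pm.
 \label{eq:flux}
\end{equation}
By Sard's theorem this holds for almost every $t>0$.

\emph{Energy.} Away from the poles, $d\chi=-i\chi\,\sigma^{-1}{*}dH$. Since $\sigma=1$ on $\Omega$,
\[
 |\nabla F_{\mathbf a}|^2=\bigl(u'(H)^2+u(H)^2\bigr)\sigma^{-1}|\nabla H|^2\qquad\text{a.e. in }\Omega.
\]
Enlarge the domain of integration to $\D$, and use the coarea formula and \eqref{eq:flux}. This gives
\[
 E(F_{\mathbf a})\le\sum_\pm2\pi n_\pm\int_0^\infty\bigl(u'(\pm t)^2+u(\pm t)^2\bigr)\,dt
 =\sum_\pm\mathcal E_{n_\pm}(g_\pm),
\]
where the last step is the substitution $r=e^{-t/n_\pm}$. The field is bounded and locally Lipschitz away from finitely many points, which have zero capacity. Hence it lies in $H^1(\Omega;\C)$.

\emph{Mass.} Put $A_\pm(t)=\int_{\{\pm H>t\}}\sigma\,dx$ for $t\ge0$. At a regular value $t>0$,
\[
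 -A_\pm'(t)=\int_{\{\pm H=t\}}\frac{\sigma}{|\nabla H|}\,ds.
\]
Apply \eqref{eq:flux} and the Cauchy--Schwarz inequality, then the planar isoperimetric inequality, and then $\sigma\le1$:
\[
 -2\pi n_\pm A_\pm'(t)\ge\operatorname{Length}\{\pm H=t\}^2
 \ge4\pi\,\bigl|\{\pm H>t\}\bigr|\ge4\pi A_\pm(t).
\]
Since $A_\pm$ is nonincreasing, it follows that $A_\pm(t)\le A_\pm(0)e^{-2t/n_\pm}$. Because $(g_\pm^2)'\ge0$, the layer-cake formula yields
\begin{align*}
 \int_{\{\pm H>0\}}\sigma\bigl(1-|F_{\mathbf a}|^2\bigr)\,dx
 &=\int_0^1(g_\pm^2)'(r)\,A_\pm(-n_\pm\log r)\,dr\\
 &\le A_\pm(0)\int_0^1(g_\pm^2)'(r)\,r^2\,dr
 =A_\pm(0)\bigl(1-\mathcal M(g_\pm)\bigr).
\end{align*}
On $\{H=0\}$ one has $|F_{\mathbf a}|=1$. Adding the three regions gives
\[
 \int_\D\sigma|F_{\mathbf a}|^2\,dx\ge\min_\pm\mathcal M(g_\pm)\int_\D\sigma\,dx
 \ge|\Omega|\min_\pm\mathcal M(g_\pm).
\]
By \eqref{eq:sigma} and $|F_{\mathbf a}|\le1$, the region $\D\setminus\Omega$ contributes at most $\delta$ to the left-hand side.
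\end{proof}

\section{Simultaneous centering}\label{sec:center}
We now choose the parameters so that \eqref{eq:moments} holds. Two standard facts are used~\cite{MS}. If a real vector bundle of rank $r$ has $w_r\ne0$, then every continuous section vanishes somewhere. The same is true of a complex bundle of rank $r$ with $c_r\ne0$. Note also that $L^2(\Omega)\subset L^1(\Omega)$, since $|\Omega|<\infty$.

\subsection{Centering the folded fields}
The translation $v$ takes care of the constant weight.

\begin{lemma}\label{lem:center}
For each $\xi\in X_m$ there is exactly one $v_\xi\in V_\xi$ such that
\[
 \int_\Omega W(\Phi_\xi-v_\xi)\,dx=0.
\]
The map $\xi\mapsto v_\xi$ is a continuous section of $V_m$.
\end{lemma}
\begin{proof}
Let $G(r)=\int_0^rf$. This function is convex, strictly increasing, and $1$-Lipschitz. Define
\[
 J_\xi(v)=\int_\Omega\bigl[G(|\Phi_\xi-v|)-G(|\Phi_\xi|)\bigr]\,dx,
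 \qquad\text{so that}\quad
 \nabla J_\xi(v)=-\int_\Omega W(\Phi_\xi-v)\,dx.
\]
The function $v\mapsto G(|y-v|)$ is strictly convex along every line not containing $y$. Lines are null sets for the image measure in Proposition~\ref{prop:fold}, because $d\ge2$. Thus $J_\xi$ is strictly convex and has at most one critical point.

Since $|\Phi_\xi(x)|\le|x|$, the quantity $-W(\Phi_\xi(x)-v)\cdot v/|v|$ tends to $1$ as $|v|\to\infty$, uniformly in $\xi$ and locally uniformly in $x$. It is bounded by $1$ in absolute value, and $|\Omega|<\infty$. Hence there is a constant $C$, independent of $\xi$, such that $\nabla J_\xi(v)\cdot v>0$ whenever $|v|\ge C$. So $J_\xi$ has a minimum point $v_\xi$, and $|v_\xi|<C$.

By dominated convergence, $\nabla J_\xi(v)$ is jointly continuous in $(\xi,v)$. If $\xi_n\to\xi$, every limit point of the bounded sequence $v_{\xi_n}$ is therefore a critical point of $J_\xi$. By uniqueness it equals $v_\xi$.
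\end{proof}

The remaining $m$ weights impose $md$ equations on a manifold of dimension $md$. The next lemma shows that they cannot be avoided.

\begin{lemma}\label{lem:class}
For every $m\ge1$, one has $w_d(V_m)^m\ne0$ in $H^{md}(X_m;\Z/2)$.
\end{lemma}
\begin{proof}
Put $x_j=w_1(L_j)$ and $z_j=w_d(V_j)$. The Whitney product formula applied to \eqref{eq:splitting} gives
\begin{equation}
 (1+x_j)\,w(V_j)=w(V_{j-1}).
 \label{eq:whitney}
\end{equation}
Both $V_j$ and $V_{j-1}$ have rank $d$. The components of \eqref{eq:whitney} in degrees $d+1$ and $d$ are therefore
\[
 x_jz_j=0,\qquad z_j+x_jw_{d-1}(V_j)=z_{j-1}.
\]
Multiplying the second identity by $z_j$ gives $z_j^2=z_jz_{j-1}$, and hence
\[
 z_j^{\,j}=z_j\,z_{j-1}^{\,j-1}.
\]
Solving \eqref{eq:whitney} for $w(V_j)$ also gives
\[
 z_j=\sum_{i=0}^dx_j^{\,d-i}\,w_i(V_{j-1}).
\]
The class $z_{j-1}^{\,j-1}$ has degree $\dim X_{j-1}$, so its product with $w_i(V_{j-1})$ vanishes for $i>0$. Consequently
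\[
 z_j^{\,j}=x_j^{\,d}\,z_{j-1}^{\,j-1}.
\]
By the Leray--Hirsch theorem~\cite[Theorem~4D.1]{Hatcher}, $H^*(X_j;\Z/2)$ is a free $H^*(X_{j-1};\Z/2)$-module with basis $1,x_j,\dots,x_j^{\,d}$. Thus $z_j^{\,j}\ne0$ whenever $z_{j-1}^{\,j-1}\ne0$. The induction starts from $z_0^{\,0}=1$.
\end{proof}

\begin{proposition}\label{prop:centerfold}
For any real $\phi_1,\dots,\phi_m\in L^1(\Omega)$ there is $\xi\in X_m$ such that the field $F_\xi=W(\Phi_\xi-v_\xi)$ satisfies
\[
 \int_\Omega F_\xi\,dx=\int_\Omega\phi_1F_\xi\,dx=\dots=\int_\Omega\phi_mF_\xi\,dx=0.
\]
\end{proposition}
\begin{proof}
The first integral vanishes for every $\xi$ by Lemma~\ref{lem:center}. This settles the case $m=0$. For $m\ge1$, note that $|F_\xi|\le1$ and that $F_\xi(x)$ is continuous in $\xi$ for each $x$. By dominated convergence, the other $m$ integrals form a continuous section of $V_m^{\oplus m}$ over $X_m$. This bundle has rank $md$, and its top Stiefel--Whitney class is $w_d(V_m)^m$. Lemma~\ref{lem:class} shows that the section has a zero.
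\end{proof}

\subsection{Centering the Green fields}
We return to the setting of Section~\ref{sec:green}.

\begin{proposition}\label{prop:centergreen}
For any real $\phi_1,\dots,\phi_{k-1}\in L^1(\Omega)$ there is $\mathbf a\in\overline\D^{\,k}$ such that $F_{\mathbf a}$ satisfies \eqref{eq:moments}.
\end{proposition}
\begin{proof}
\emph{Face identities.} Let $\mathcal F(\mathbf a)\in\C^k$ be the vector of the $k$ integrals in \eqref{eq:moments}. By Lemma~\ref{lem:phase}, the field $F_{\mathbf a}$ depends continuously on $\mathbf a$ for convergence in measure, and $|F_{\mathbf a}|\le1$. Hence $\mathcal F$ is continuous on $\overline\D^{\,k}$. On the face $|a_j|=1$ one has $\psi_{a_j}=0$ and $\chi_{a_j}=-a_j$. Therefore
\begin{equation}
 a_j^{-\varepsilon_j}\mathcal F(\mathbf a)\ \text{ is independent of }a_j\text{ on the face }|a_j|=1.
 \label{eq:faces}
\end{equation}

\emph{The degree.} Regard $S^2$ as $\overline\D/\partial\D$. Form a complex line bundle $\Lambda$ over $S^2$ from $\overline\D\times\C$ by identifying $(a,a\zeta)$ with $(a',a'\zeta)$ for $|a|=|a'|=1$. The function $a\mapsto a$ is a section with one simple zero, so $c_1(\Lambda)$ generates $H^2(S^2;\Z)$.

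Let $\Lambda_j$ be the pullback of $\Lambda$ from the $j$-th factor of $(S^2)^k$, and put $y_j=c_1(\Lambda_j)$. The identities \eqref{eq:faces} say exactly that $\mathcal F$ is a continuous section of the direct sum of $k$ copies of $\Lambda_1^{\varepsilon_1}\otimes\dots\otimes\Lambda_k^{\varepsilon_k}$. Since $y_j^2=0$, the top Chern class of this sum is
\[
 (\varepsilon_1y_1+\dots+\varepsilon_ky_k)^k
 =k!\,\varepsilon_1\cdots\varepsilon_k\;y_1\cdots y_k\ne0.
\]
Hence $\mathcal F$ has a zero.
\end{proof}
For $k=2$ and opposite signs, this is the degree $-2$ computed in~\cite{LLZ}. The zero may lie on a face, or at a point where poles coincide. Proposition~\ref{prop:green} covers those parameters too.

\section{The spectral conclusions}\label{sec:conclusion}

\subsection{The ball comparison and P\'olya's inequality}
\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Put $m=k-1$ and choose $R$ with $2^m\omega_dR^d=|\Omega|$. Given real $\phi_1,\dots,\phi_m\in L^2(\Omega)$, Proposition~\ref{prop:centerfold} provides a field $F_\xi$ satisfying \eqref{eq:moments}. By Proposition~\ref{prop:fold}, it is nonzero and $E(F_\xi)\le p_d^2R^{-2}M(F_\xi)$. Lemma~\ref{lem:maxmin} gives $\mu_k(\Omega)\le p_d^2R^{-2}$, which is \eqref{eq:ball}.
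\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polya}]
Divide the right-hand side of \eqref{eq:ball} by that of \eqref{eq:polya} and raise the quotient to the power $d/2$. Since $\omega_d=\pi^{d/2}/\Gamma(d/2+1)$, the result is
\begin{equation}
 \frac{2^{k-1}}{k}\cdot\frac{p_d^{\,d}}{2^d\,\Gamma(d/2+1)^2}.
 \label{eq:ratio}
\end{equation}
The sequence $2^{k-1}/k$ is nondecreasing. For $k\le d$, Lemma~\ref{lem:pd} therefore bounds \eqref{eq:ratio} by
\[
 q_d=\frac{(d+3/2)^{d/2}}{2d\,\Gamma(d/2+1)^2}.
\]
It remains to check that $q_d<1$. For $d\le10$, direct evaluation gives the following values, rounded upward.
\begin{center}
\begin{tabular}{cccccccccc}
\toprule
$d$&2&3&4&5&6&7&8&9&10\\
\midrule
$q_d$&0.88&0.91&0.95&0.98&0.98&0.95&0.89&0.80&0.70\\
\bottomrule
\end{tabular}
\end{center}
For $d\ge9$,
\[
 \frac{q_{d+2}}{q_d}
 =\frac{4d\,(d+7/2)}{(d+2)^3}\Bigl(1+\frac{2}{d+3/2}\Bigr)^{d/2}
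 <\frac{4\exp(1)}{d+2}<1.
\]
Hence $q_d<1$ for every $d\ge2$.
\end{proof}

\begin{remark}
P\'olya's inequality holds whenever \eqref{eq:ratio} is at most one. By Stirling's formula, this includes all $k\le(\frac12-o(1))\,d\log_2d$ as $d\to\infty$.
\end{remark}

\subsection{Comparison with the first Dirichlet eigenvalue}
\begin{proof}[Proof of Corollary~\ref{cor:LW}]
Let $j$ be the first positive zero of $J_{d/2-1}$. The Faber--Krahn inequality gives $\lambda_1(\Omega)\ge j^2(\omega_d/|\Omega|)^{2/d}$. By Theorem~\ref{thm:ball} and Lemma~\ref{lem:pd}, it suffices to prove
\begin{equation}
 j^2>4^{1-1/d}\,(d+3/2).
 \label{eq:LWcheck}
\end{equation}
Rayleigh's formula for the positive zeros of $J_\nu$ is~\cite[Section~15.51]{Watson}
\[
 \sum_{n\ge1}j_{\nu,n}^{-6}=\frac{1}{32(\nu+1)^3(\nu+2)(\nu+3)}.
\]
With $\nu=d/2-1$ it yields $j^2>d\,[(d+2)(d+4)]^{1/3}$. For $d=5,6,7$, this lower bound exceeds $19.8$, $25.8$, $32.3$, respectively. The corresponding right-hand sides of \eqref{eq:LWcheck} are less than $19.8$, $23.9$, $28$. For $d\ge8$,
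\[
 [(d+2)(d+4)]^{1/3}\ge120^{1/3}>4.9>4+6/d,
\]
so $j^2>4(d+3/2)$.
\end{proof}

\subsection{The planar bounds}
\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Combine Propositions~\ref{prop:green} and~\ref{prop:centergreen} with Lemma~\ref{lem:maxmin}, and let $\delta\to0$. For all admissible profiles $g_\pm$ we obtain
\begin{equation}
 \mu_{n_++n_-}(\Omega)\,|\Omega|\le
 \frac{\mathcal E_{n_+}(g_+)+\mathcal E_{n_-}(g_-)}{\min\{\mathcal M(g_+),\mathcal M(g_-)\}}.
 \label{eq:planegeneral}
\end{equation}
The three polynomials below increase from $0$ to $1$ on $[0,1]$.
\begin{center}
\begin{tabular}{cccc}
\toprule
$g(r)$&$n$&$\mathcal E_n(g)$&$\mathcal M(g)$\\
\midrule
$r(7-2r^2)/5$&1&$166\pi/75$&$97/150$\\
$1-(1-r^2)^3$&2&$91\pi/15$&$9/14$\\
$1-(1-r^2)^2$&2&$5\pi$&$8/15$\\
\bottomrule
\end{tabular}
\end{center}
For $k=3$, take $(n_+,n_-)=(2,1)$ and use the first two rows. Since $97/150>9/14$, inequality \eqref{eq:planegeneral} gives
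\[
 \mu_3(\Omega)\,|\Omega|\le\frac{14}{9}\Bigl(\frac{91}{15}+\frac{166}{75}\Bigr)\pi=\frac{322}{25}\,\pi.
\]
For $k=4$, take $(n_+,n_-)=(2,2)$ and use the last row on both branches. The bound is $\frac{15}{8}\cdot10\pi=\frac{75}{4}\pi$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BH} D. Bucur and A. Henrot, Maximization of the second non-trivial Neumann eigenvalue, \emph{Acta Math.} 222 (2019), 337--361.

\bibitem{DaiSun} G. Dai and Y. Sun, P\'olya's conjecture for Neumann eigenvalues of annuli, arXiv:2610.05146.

\bibitem{Filonov} N. Filonov, On the P\'olya conjecture for the Neumann problem in planar convex domains, \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{FLPS23} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, P\'olya's conjecture for Euclidean balls, \emph{Invent. Math.} 234 (2023), 129--169.

\bibitem{FLPS26} N. Filonov, M. Levitin, I. Polterovich and D. A. Sher, P\'olya's conjecture for higher-dimensional Neumann balls, arXiv:2607.29305.

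\bibitem{FL} P. Freitas and R. S. Laugesen, Two balls maximize the third Neumann eigenvalue in hyperbolic space, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 23 (2022), 1325--1355.

\bibitem{GNP} A. Girouard, N. Nadirashvili and I. Polterovich, Maximization of the second positive Neumann eigenvalue for planar domains, \emph{J. Differential Geom.} 83 (2009), 637--661.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

\bibitem{HJLW} X. He, R. Jiang, F. Lin and Z. Wang, New qualitative and quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture, arXiv:2610.19455.

\bibitem{KS} M. Karpukhin and D. Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{Kellner} R. Kellner, On a theorem of P\'olya, \emph{Amer. Math. Monthly} 73 (1966), 856--858.

\bibitem{Kroger} P. Kr\"oger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, \emph{J. Funct. Anal.} 106 (1992), 353--357.

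\bibitem{Laugesen} R. S. Laugesen, Well-posedness of Weinberger's center of mass by Euclidean energy minimization, \emph{J. Geom. Anal.} 31 (2021), 8762--8779.

\bibitem{LW} H. A. Levine and H. F. Weinberger, Inequalities between Dirichlet and Neumann eigenvalues, \emph{Arch. Rational Mech. Anal.} 94 (1986), 193--208.

\bibitem{LiBall} Y. Li, P\'olya's conjecture for the Neumann eigenvalues on Euclidean balls, arXiv:2607.25958.

\bibitem{LiShell} Y. Li, P\'olya's conjecture for Neumann eigenvalues of spherical shells, arXiv:2610.31464.

\bibitem{LLZ} M. Liu, Z. Long and W. Zou, A sharp two-disk bound for the second positive Neumann eigenvalue under a curvature upper bound, arXiv:2609.26609.

\bibitem{MS} J. W. Milnor and J. D. Stasheff, \emph{Characteristic Classes}, Princeton University Press, 1974.

\bibitem{Nadirashvili} N. Nadirashvili, Isoperimetric inequality for the second eigenvalue of a sphere, \emph{J. Differential Geom.} 61 (2002), 335--340.

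\bibitem{Petrides} R. Petrides, Maximization of the second conformal eigenvalue of spheres, \emph{Proc. Amer. Math. Soc.} 142 (2014), 2385--2394.

\bibitem{Polya54} G. P\'olya, \emph{Mathematics and Plausible Reasoning}, Princeton University Press, 1954.

\bibitem{Polya61} G. P\'olya, On the eigenvalues of vibrating membranes, \emph{Proc. London Math. Soc. (3)} 11 (1961), 419--433.

\bibitem{PS} L. Provenzano and A. Savo, On the isoperimetric inequality for the first positive Neumann eigenvalue on the sphere, arXiv:2603.04236.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{Simader} C. G. Simader, \emph{On Dirichlet's Boundary Value Problem}, Lecture Notes in Mathematics 268, Springer, 1972.

\bibitem{Szego} G. Szeg\H{o}, Inequalities for certain eigenvalues of a membrane of given area, \emph{J. Rational Mech. Anal.} 3 (1954), 343--356.

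\bibitem{TW} Q. Tang and Z. Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, arXiv:2610.13139.

\bibitem{Watson} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Weinberger} H. F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, \emph{J. Rational Mech. Anal.} 5 (1956), 633--636.
\end{thebibliography}

\end{document}
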